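\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath,bm,enumitem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\HH}{\bm{H}}
\newcommand{\EB}{\mathcal{E}}
\newcommand{\unc}{\bm{k}}
\newcommand{\pp}{\bm{p}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dev}[1]{[\![#1]\!]}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Uniformly bounded representations of hyperbolic groups]{Uniformly bounded representations modelled on weighted $L_2$-spaces and $M_d$-weak amenability of hyperbolic groups}
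\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every hyperbolic group has a family $(\pi_t)_{0<t\le 1}$ of Hilbert space representations, all bounded by one constant, with coefficients $e^{-tk}$, where $k$ is comparable at large scale to the word length. This answers a question raised by Ozawa in 2007. Along each geodesic, the relevant orbit of $\pi_t$ is equivalent to the trigonometric system in a weighted $L_2$-space. We then deduce that hyperbolic groups are $M_d$-weakly amenable for every $d$, as asked by Vergara, and that they satisfy the strict form of the spectral conjecture of Boucher and \v{S}pakula. We also show that $k$ cannot in general be replaced with the word length, even in a free group.
\end{abstract}

\maketitle

\section{Introduction}\noindent
Our point of departure is a well-known theorem on free groups. A \emph{representation} of a group will be a homomorphism $\pi$ into the invertible operators on a complex Hilbert space. It is \emph{uniformly bounded} if $\abs{\pi}:=\sup_g\norm{\pi(g)}<\infty$, and its \emph{coefficients} are the functions $g\mapsto\langle\pi(g)v,w\rangle$.

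\begin{theorem}[Pytlik and Szwarc \cite{PS}]\label{thm:PS}
Let $F$ be a free group with its usual word length. For each $\lambda\in\CC$ with $\abs{\lambda}<1$ there are a representation $\pi_\lambda$ of $F$ and a unit vector $v$ such that
\[
\langle\pi_\lambda(g)v,v\rangle=\lambda^{\abs{g}},\quad g\in F,\qquad\text{and}\qquad
\abs{\pi_\lambda}\le 2\,\frac{\abs{1-\lambda^2}}{1-\abs{\lambda}}.
\]
\end{theorem}

Thus the trivial representation of $F$ is a limit of representations which share a common bound and have coefficients vanishing at infinity. Dooley \cite{Dooley} obtained a family with these features for $\mathrm{Sp}(n,1)$, where property (T) rules out unitary representations if $n\ge 2$. Ozawa \cite{Ozawa} proved that, on any hyperbolic group, the functions $r^{\abs{g}}$, $0<r<1$, form a bounded set of Herz--Schur multipliers, and he concluded that hyperbolic groups are weakly amenable. His argument produces no representations, and he asked the following.

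\begin{question}[{\cite[Section 1]{Ozawa}}]\label{question:O}
Does every hyperbolic group have a family of uniformly bounded representations like those of \cite{Dooley,PS}?
\end{question}

Such families are known for groups acting properly on finite-dimensional CAT(0) cube complexes \cite{GH}. For general hyperbolic groups, the closest result is due to Boucher and \v{S}pakula \cite{BS}. They obtained uniformly bounded boundary representations for a range of parameters which, on Hilbert spaces, stays away from the trivial representation as soon as the boundary has dimension greater than $2$. They approach the trivial representation on subspaces of $L_p$ with $p$ large. Earlier, Lafforgue \cite{Lafforgue} had constructed Hilbert space representations which, instead of being bounded, have small exponential growth.

In this paper we answer Question~\ref{question:O} in the affirmative. Let $X$ be the vertex set of a connected graph of bounded degree, with path metric $\rho$ and Gromov product
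\[
(x|y)_o=\tfrac12\left(\rho(o,x)+\rho(o,y)-\rho(x,y)\right).
\]
We assume throughout that $X$ is \emph{hyperbolic}, that is, there is an integer $\delta\ge 1$ with
\begin{equation}\label{eq:hyp}
(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta,\quad o,x,y,z\in X.
\end{equation}
We put $G=\Aut(X)$. The main example is the Cayley graph of a hyperbolic group. We write $\tau_n(s)=e^{2\pi i ns}$ for $n\in\ZZ$ and $\abs{s}\le 1/2$.

\begin{theorem}\label{thm:Main}
There is a symmetric $G$-invariant kernel $k$ on $X$, with $\rho\le k\lesssim 1+\rho$, that has the following property. For each $\zeta\in\CC$ with $\Rea\zeta>0$ there are a representation $\pi_\zeta$ of $G$ on a Hilbert space $\XX_\zeta$, and maps $\Phi_\zeta\colon X\to\XX_\zeta$ and $\Psi_\zeta\colon X\to\XX_\zeta^*$, such that
\begin{enumerate}[label=(\roman*), leftmargin=*, widest=iii]
\item\label{M:coef} for all $g\in G$ and $x$, $y\in X$,
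\[
\pi_\zeta(g)\Phi_\zeta(x)=\Phi_\zeta(gx),\qquad \langle\Phi_\zeta(x),\Psi_\zeta(y)\rangle=e^{-\zeta k(x,y)};
\]
\item\label{M:bound} if $\abs{\zeta}\le M\min\{1,\Rea\zeta\}$, then $\abs{\pi_\zeta}$, $\norm{\Phi_\zeta(x)}$ and $\norm{\Psi_\zeta(x)}$ are bounded by a constant that depends only on $X$ and $M$;
\item\label{M:c0} every coefficient of $\pi_\zeta$ tends to zero as $\rho(o,go)\to\infty$, where $o$ is any fixed vertex; and
\item\label{M:trig} for $0<t\le 1$, every geodesic $(x_n)_{n=0}^m$ and all scalars $(c_n)_{n=0}^m$,
\[
\Big\lVert\sum_{n=0}^m c_n\Phi_t(x_n)\Big\rVert^2\approx\int_{-1/2}^{1/2}\Big\lvert\sum_{n=0}^m c_n\tau_n(s)\Big\rvert^2\frac{t}{t^2+s^2}\,ds,
\]
with constants that depend only on $X$.
\end{enumerate}
\end{theorem}

The essential point is that the bounds in \ref{M:bound} do not deteriorate as $\zeta=t\to 0^+$.

Our first application concerns the multiplier algebras of Pisier \cite{Pisier}. Given a discrete group $\Gamma$, an integer $d\ge 2$ and $\varphi\colon\Gamma\to\CC$, let $\norm{\varphi}_{M_d}$ be the infimum of $\prod_{i=1}^d\sup_g\norm{\xi_i(g)}$ over all factorizations
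\[
\varphi(g_1\cdots g_d)=\xi_1(g_1)\cdots\xi_d(g_d),\quad g_1,\dots,g_d\in\Gamma,
\]
where $\xi_i(g)\colon H_i\to H_{i-1}$ are operators between Hilbert spaces and $H_0=H_d=\CC$. The group $\Gamma$ is \emph{$M_d$-weakly amenable} if the constant function $1$ is the pointwise limit of an $M_d$-bounded net of finitely supported functions. The case $d=2$ is weak amenability. Vergara established this property, for all $d$, for groups acting properly on finite-dimensional CAT(0) cube complexes \cite{V1} and for simple Lie groups of rank one with finite center \cite{V2}. He asked whether hyperbolic groups have it \cite[Question 1.9]{V2}. They do, and one sequence serves for every $d$.

\begin{theorem}\label{thm:Md}
Let $\Gamma$ be a hyperbolic group or, more generally, a group that acts on $X$ with finite vertex stabilizers. There are a constant $C$ and finitely supported functions $\varphi_n=\langle\sigma_n(\cdot)v_n,w_n\rangle$ on $\Gamma$, converging pointwise to $1$, such that $\sigma_n$ is a representation with $\abs{\sigma_n}\le C$, and $\norm{v_n}\,\norm{w_n}\le C$. In particular, $\norm{\varphi_n}_{M_d}\le C^{d+1}$, and $\Gamma$ is $M_d$-weakly amenable for every $d\ge 2$.
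\end{theorem}

We also obtain the spectral conjecture \cite[Conjecture 1]{BS} in its stricter variant, proposed there as well, in which the bound depends only on the group.

\begin{corollary}\label{cor:spectral}
For every infinite hyperbolic group $\Gamma$ there is a constant $C$ with the following property. Given a finite set $F\subseteq\Gamma$ and $\epsilon>0$, there are a representation $\pi$ of $\Gamma$ with $\abs{\pi}\le C$ and without nonzero invariant vectors, and a unit vector $v$, such that $\norm{\pi(g)v-v}\le\epsilon$ for all $g\in F$.
\end{corollary}

For unitary representations, families of this kind are obtained by exponentiating a cocycle. As pointed out in \cite{BS}, that correspondence is not available for uniformly bounded representations. Cocycles play no role in this paper.

One may wonder whether $k$ can be taken to be $\rho$, as in Theorem~\ref{thm:PS} and in Ozawa's theorem. For $\rho$ the representations exist, but the uniform bounds may fail.

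\begin{theorem}\label{thm:Word}
\leavevmode
\begin{enumerate}[label=(\roman*), leftmargin=*, widest=ii]
\item\label{W:yes} If $o\in X$ and $\abs{\lambda}<1$, then $g\mapsto\lambda^{\rho(o,go)}$ is a coefficient of a uniformly bounded representation of $G$.
\item\label{W:no} The free group of rank $3$ has a finite generating set whose word length satisfies
\[
\norm{r^{\abs{\,\cdot\,}}}_{M_3}\ge\frac{r}{4(1-r)},\quad 0<r<1.
\]
\end{enumerate}
\end{theorem}

The construction has some parallels with Ansorena's work on conditional bases \cite{Ansorena}. There, the trigonometric system in the power-weighted space
\[
\HH_\beta=L_2([-1/2,1/2],\abs{s}^\beta\,ds),\quad \abs{\beta}<1,
\]
serves as a non-orthogonal Hilbertian model. The model is planted in a larger space by means of a norm, due to Dilworth, Kalton and Kutzarova \cite{DKK}, that measures separately the block averages of a sequence and its deviations from them. Operators are then estimated by squeezing the norm between a lower (Besselian) and an upper (Hilbertian) estimate \cite[Lemma 2.4]{Ansorena}. Here we plant a weighted trigonometric system along all the geodesics of $X$ at once. Cones take the place of blocks, certain spaces of analytic functions take the place of averages, and squeezing controls the passage from a cone to a smaller one. The theorems of \cite{Ansorena} are needed only for our last result, in which the power weights reappear.

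Recall that a basic sequence $(y_n)$ is \emph{$r$-Besselian} if $\norm{(c_n)}_r\lesssim\norm{\sum c_ny_n}$, and \emph{$q$-Hilbertian} if $\norm{\sum c_ny_n}\lesssim\norm{(c_n)}_q$. Its conditionality parameter $\unc_m$ is the supremum of the norms of the coordinate projections onto sets with at most $m$ elements.

\begin{theorem}\label{thm:Power}
Let $0<\alpha<1$. There are a representation $\pi$ of $G$ on a Hilbert space $\XX$, with $\abs{\pi}$ bounded independently of $\alpha$, and an equivariant map $\Phi\colon X\to\XX$ such that, uniformly over all geodesic rays $(x_n)_{n=0}^\infty$, the sequence $(\Phi(x_n))_{n=0}^\infty$ is equivalent to $(\tau_n)_{n=0}^\infty$ in $\HH_{-\alpha}$. This basic sequence is $r$-Besselian exactly for $r\ge 2$, it is $q$-Hilbertian exactly for $q\le 2/(1+\alpha)$, and $\unc_m\approx m^{\alpha/2}$.
\end{theorem}

Four sections follow. Section~\ref{sect:preliminary} contains the geometric tools and the construction of $k$. Theorem~\ref{thm:Main} is proved in Section~\ref{sect:Main}. Section~\ref{sect:Md} deals with Theorem~\ref{thm:Md}, Corollary~\ref{cor:spectral} and Theorem~\ref{thm:Word}, and Section~\ref{sect:Power} with Theorem~\ref{thm:Power}.

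We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. Unless we say otherwise, $C$ depends only on $X$ and on the parameters shown as subscripts. Closed balls are denoted by $B(x,r)$, and $x\sim y$ means that $x$ and $y$ are adjacent.

\section{Preliminary results}\label{sect:preliminary}\noindent
The Gromov product is $1$-Lipschitz in each of its three variables, and $0\le(x|y)_o\le\rho(o,x)$. Its definition and the triangle inequality give
\begin{align}
(x|y)_o+(o|y)_x&=\rho(o,x),\label{eq:sum}\\
(y|y')_v&=(y|y')_x+\rho(x,v)-(y|v)_x-(y'|v)_x,\label{eq:move}\\
(v|y)_o&\le(x|y)_o\quad\text{if $v$ is on a geodesic from $o$ to $x$.}\label{eq:mono}
\end{align}
We will often use \eqref{eq:sum} without comment. It is a standard consequence of \eqref{eq:hyp} that, for every geodesic $[y,z]$,
\begin{equation}\label{eq:near}
\rho(x,[y,z])\le(y|z)_x+2\delta+1.
\end{equation}
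Hence, the tube
\[
N_r(y,z)=\{x\in X\colon (y|z)_x\le r\}
\]
meets each sphere centered at $y$ in a set whose cardinality is bounded in terms of $X$ and $r$.

We first record a form of Cannon's theorem on cone types. Given $w$, $x\in X$ and $R\in\NN$, put
\[
\beta_{w,x}(y)=\rho(w,y)-\rho(w,x)=\rho(x,y)-2(w|y)_x,\quad y\in X,
\]
and $Y_R(w,x)=\{y\in X\colon (w|y)_x\le R\}$. The \emph{$R$-type} of $w$ at $x$ is the pair formed by $Y_R(w,x)$ and the restriction of $\beta_{w,x}$ to this set.

\begin{lemma}[cf.\ \cite{Cannon}]\label{lem:types}
The number of $R$-types at $x$ is bounded by a constant that depends only on $X$ and $R$.
\end{lemma}

\begin{proof}
Let $R_1=R+3\delta+1$ and $B=B(x,R_1)$. The functions $\beta_{w,x}$ have a bounded number of restrictions to $B$. Suppose that $\beta_{w,x}=\beta_{w',x}$ on $B$. By symmetry, it suffices to prove that $\beta_{w,x}(y)=\beta_{w',x}(y)$ for every $y\in Y_R(w,x)\setminus B$.

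Let $v$ be the vertex at distance $R_1$ from $x$ on a geodesic $[x,y]$. By \eqref{eq:mono}, $(w'|v)_x=(w|v)_x\le R$. Since $(v|y)_x=R_1$, \eqref{eq:hyp} gives $(w'|y)_x\le R+\delta$. By \eqref{eq:near}, the geodesics from $w$ to $y$ and from $w'$ to $y$ meet $B$. Therefore,
\[
\beta_{w,x}(y)=\min_{u\in B}\left(\beta_{w,x}(u)+\rho(u,y)\right)=\beta_{w',x}(y).\qedhere
\]
\end{proof}

Next we introduce a variant of Mineyev's flow \cite{Mineyev}. Set $\ell=8\delta$ and fix $w\in X$. If $j\ell<\rho(w,y)\le(j+1)\ell$ for some integer $j\ge 1$, let
\[
T_w(y)=\{u\in X\colon\rho(w,u)=j\ell,\ (u|y)_w\ge j\ell-\delta\}.
\]
This is a nonempty subset of $B(y,\ell+2\delta)$. Consider the Markov chain that jumps from each such $y$ to a uniformly chosen element of $T_w(y)$, and that stops once it is in $B(w,\ell)$. Let $\mu_w^y$ be the law of its final position when it starts at $y$. Part~\ref{F:Holder} of the next lemma is essentially Mineyev's estimate.

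\begin{lemma}\label{lem:flow}
There is $\varepsilon>0$, depending only on $X$, such that the following hold.
\begin{enumerate}[label=(\roman*), leftmargin=*, widest=iii]
\item\label{F:track} If the chain started at $y$ can visit $u$, then $(u|y)_w\ge\rho(w,u)-2\delta$.
\item\label{F:Holder} $\norm{\mu_w^y-\mu_w^{y'}}_1\lesssim e^{-2\varepsilon(y|y')_w}$ for all $w$, $y$, $y'\in X$.
\item\label{F:rank} For $x\in X$ and $R\in\NN$ there is a space $V_R(x)$ of functions on $X$, with $\dim V_R(x)\lesssim_R 1$, such that for all $w$, $b\in X$ the function $y\mapsto\mu_w^y(b)$ agrees on $Y_R(w,x)$ with an element of $V_R(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\abs{u}=\rho(w,u)$. Part~\ref{F:track} is clear for $u=y$ and for $u\in T_w(y)$. Suppose that it holds for a position $u\ne y$, and let $u'\in T_w(u)$. Then $\abs{u}=\abs{u'}+\ell$, so $(u|y)_w\ge\abs{u'}$. As $(u'|u)_w\ge\abs{u'}-\delta$, \eqref{eq:hyp} gives the assertion for $u'$.

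To prove \ref{F:Holder}, let $J=\lfloor(y|y')_w/\ell\rfloor$. We may assume that $J\ge 2$. Both chains visit the spheres of radii $J\ell,(J-1)\ell,\dots,\ell$ centered at $w$. Let $1\le j<J$, and let $u$ and $u'$ be possible positions of the two chains on the sphere of radius $(j+1)\ell$. By \ref{F:track} and \eqref{eq:hyp}, $(u|u')_w\ge(j+1)\ell-4\delta\ge j\ell$. Hence, the vertex at distance $j\ell$ from $w$ on a geodesic $[w,u]$ belongs to $T_w(u)\cap T_w(u')$. Let $D\ge 2$ bound the cardinalities of the sets $T_w(\cdot)$. Run the chains, sphere by sphere, independently until they meet, and together afterwards. They fail to meet with probability at most $(1-D^{-2})^{J-1}$, and \ref{F:Holder} follows.

We turn to \ref{F:rank}. Let $n=\abs{x}$, $R'=R+3\delta$, $\beta=\beta_{w,x}$ and $y\in Y_R(w,x)$. If the chain started at $y$ can visit $u$, and $\beta(u)\ge 0$, then
\[
(x|u)_w\ge\min\{(x|y)_w,(y|u)_w\}-\delta\ge\min\{n-R,n-2\delta\}-\delta\ge n-R',
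\]
that is, $u\in Y_{R'}(w,x)$. Interrupt the chain at its first position $u$ with $\beta(u)\le\ell$, and let $\nu_w^y$ be the law of this position. A jump decreases $\beta$ by at most $\ell$. So the interrupted chain never leaves $Y_{R'}(w,x)$, and $\nu_w^y$ is supported in $B(x,\ell+2R')$. At a position $u$ with $\beta(u)>\ell$, the set $T_w(u)$ consists of those $u'\in Y_{R'}(w,x)$ such that $\beta(u')$ is the largest integer smaller than $\beta(u)$ and congruent to $-n$ modulo $\ell$, and
\[
\rho(u,u')\le\beta(u)-\beta(u')+2\delta.
\]
Thus the set $Y_R(w,x)$, and the measures $\nu_w^y$ for $y$ in it, are determined by the $R'$-type of $w$ at $x$ and the residue of $n$ modulo $\ell$. Let $V_R(x)$ be the span of the functions $y\mapsto\nu_w^y(u)$, extended by zero outside $Y_R(w,x)$, where $w\in X$ and $u\in B(x,\ell+2R')$. By Lemma~\ref{lem:types}, its dimension is bounded. The Markov property gives $\mu_w^y(b)=\sum_u\nu_w^y(u)\,\mu_w^u(b)$, which completes the proof.
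\end{proof}

The number $\varepsilon$ is fixed from now on. We define
\begin{align*}
h_w(z,y)&=(\mu_w^z\otimes\mu_w^y)\left(\{(b,b')\colon(b|b')_w\le 3\delta\}\right),\\
k(z,y)&=\sum_{w\in X}h_w(z,y).
\end{align*}
Thus $k(z,y)$ is a smoothed count of the vertices that lie between $z$ and $y$. Indeed, a point $b$ of the support of $\mu_w^z$ either equals $z$ or satisfies $(b|z)_w\ge 6\delta$, and likewise for $b'$ and $y$. By \eqref{eq:hyp},
\[
(z|y)_w\ge\min\{6\delta,(b|b')_w\}-2\delta,\qquad (b|b')_w\ge\min\{6\delta,(z|y)_w\}-2\delta.
\]
Consequently,
\begin{equation}\label{eq:h}
h_w(z,y)=\begin{cases}1&\text{if }(z|y)_w\le\delta,\\ 0&\text{if }(z|y)_w>5\delta.\end{cases}
\end{equation}

Invariant metrics with exponentially decaying double differences go back to Mineyev and Yu \cite{MY}. We need this decay together with the bound on the rank in part~\ref{K:rank} below.

\begin{proposition}\label{prop:kernel}
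The kernel $k$ is symmetric and $G$-invariant, and
\begin{enumerate}[label=(\roman*), leftmargin=*, widest=iii]
\item\label{K:Lip} $\rho\le k\lesssim 1+\rho$, and $\abs{k(z,y)-k(z,y')}\lesssim\rho(y,y')$.
\end{enumerate}
Moreover, let $x\in X$, $R\in\NN$, and let $Z$, $Y\subseteq X$ satisfy $(z|y)_x\le R$ for all $z\in Z$ and $y\in Y$. Then,
\begin{enumerate}[label=(\roman*), leftmargin=*, widest=iii, start=2]
\item\label{K:Holder} for all $z$, $z'\in Z$ and $y$, $y'\in Y$,
\[
\abs{k(z,y)-k(z',y)-k(z,y')+k(z',y')}\lesssim_R e^{-\varepsilon(y|y')_x};
\]
\item\label{K:rank} the matrix $(k(z,y))_{z\in Z,\,y\in Y}$ has rank $\lesssim_R 1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Symmetry and invariance are clear, and \eqref{eq:h} and \eqref{eq:near} give $\rho\le k\lesssim 1+\rho$. If $y\sim y'$, then $h_w(z,y)-h_w(z,y')$ vanishes unless $w\in N_{5\delta+1}(y,z)$, and its modulus is $\lesssim e^{-2\varepsilon\rho(w,y)}$ by Lemma~\ref{lem:flow}\ref{F:Holder}. Summing over $w$ we obtain \ref{K:Lip}.

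Let $\Delta_w$ be the double difference in \ref{K:Holder} with $h_w$ in place of $k$. It is the integral of an indicator function against $(\mu_w^z-\mu_w^{z'})\otimes(\mu_w^y-\mu_w^{y'})$. Hence,
\[
\abs{\Delta_w}\lesssim\exp\left(-2\varepsilon\left((z|z')_w+(y|y')_w\right)\right).
\]
Fix geodesics from $x$ to $z$, $z'$, $y$ and $y'$. If $\Delta_w\ne 0$ then, by \eqref{eq:h}, \eqref{eq:hyp} and \eqref{eq:near}, $w$ is within $8\delta+1$ of a vertex $v$ on one of them. Put $s=\rho(x,v)$ and $m=(y|y')_x$. If $v\in[x,y]\cup[x,y']$, then $(z|z')_v\ge s-2R$ by \eqref{eq:mono} and \eqref{eq:move}, while $(y|y')_v\ge\max\{0,m-s\}$. If $v\in[x,z]\cup[x,z']$, the same formulas give $(y|y')_v\ge m+s-2R$. In both cases,
\[
(z|z')_v+(y|y')_v\ge\frac{m+s}{2}-2R.
\]
So $\abs{\Delta_w}\lesssim_R e^{-\varepsilon(m+s)}$. Each value of $s$ arises from a bounded number of vertices $w$, and \ref{K:Holder} follows.

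To prove \ref{K:rank}, let $W$ be the set of all $w$ with $Y\subseteq Y_{R+\delta}(w,x)$. By \eqref{eq:hyp}, $Z\subseteq Y_{R+\delta}(w,x)$ whenever $w\notin W$. Write $k=k_1+k_2$, where $k_1=\sum_{w\in W}h_w$. A finite-dimensional space of functions is closed under pointwise limits. Hence, by Lemma~\ref{lem:flow}\ref{F:rank}, every row $k_1(z,\cdot)|_Y$ belongs to $V_{R+\delta}(x)|_Y$, and every column $k_2(\cdot,y)|_Z$ belongs to $V_{R+\delta}(x)|_Z$. The rank is therefore at most $2\dim V_{R+\delta}(x)$.
\end{proof}

We end this section with the cones on which we will work. The sets
\begin{align*}
Y(o,x)&=\{y\in X\colon(o|y)_x\le 2\delta\},\\
Z(o,x)&=\{z\in X\colon(z|y)_x\le 3\delta\text{ for all }y\in Y(o,x)\}
\end{align*}
are the regions in front of $x$ and behind $x$ for a traveller coming from $o$. The first contains $x$ and its neighbors, and $Y(o,o)=X$. The second contains $o$ and $x$ and, by \eqref{eq:hyp},
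\begin{equation}\label{eq:behind}
(o|z)_x>3\delta\implies z\in Z(o,x).
\end{equation}

\begin{lemma}\label{lem:nest}
Suppose that $(o|x')_x\le\delta$ and $(o'|x)_{x'}\ge 8\delta$. Then, $Z(o,x)\subseteq Z(o',x')$, $Y(o',x')\subseteq Y(o,x)$, and
\[
(y|y')_x\ge(y|y')_{x'}+\rho(x,x')-6\delta,\quad y,y'\in Y(o',x').
\]
\end{lemma}

\begin{proof}
We have $\rho(x,x')\ge 8\delta$ and $x'\in Y(o,x)$. If $z\in Z(o,x)$, then $(z|x')_x\le 3\delta$, whence $(z|x)_{x'}\ge 5\delta$. By \eqref{eq:hyp}, $(o'|z)_{x'}\ge 4\delta$, and $z\in Z(o',x')$ by \eqref{eq:behind}.

In particular $x\in Z(o',x')$, that is, $(x|y)_{x'}\le 3\delta$ for all $y\in Y(o',x')$. Together with \eqref{eq:move}, this gives the last assertion. It also gives $(x'|y)_x\ge 5\delta$. Since $\delta\ge(o|x')_x\ge\min\{(o|y)_x,5\delta\}-\delta$, we get $y\in Y(o,x)$.
\end{proof}

\section{Representations with coefficients $e^{-\zeta k}$, $\Rea\zeta>0$}\label{sect:Main}\noindent
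We begin by attaching a Hilbert space to each cone. Let $P(o,x)$ be the space of complex functions on $Y(o,x)$ spanned by the constants and by
\[
k(z,\cdot)-k(z',\cdot)\quad\text{and}\quad y\mapsto\mu_z^y(b),\qquad z,z'\in Z(o,x),\ b\in X.
\]
By Lemma~\ref{lem:flow}\ref{F:rank} and Proposition~\ref{prop:kernel}\ref{K:rank}, $\dim P(o,x)\lesssim 1$. Set
\[
[p]=\sup_{y,y'\in Y(o,x)}\abs{p(y)-p(y')}\,e^{\varepsilon(y|y')_x},\quad p\in P(o,x).
\]
By \eqref{eq:move}, $(y|y')_z\ge(y|y')_x-6\delta$ for $z\in Z(o,x)$ and $y$, $y'\in Y(o,x)$. So Lemma~\ref{lem:flow}\ref{F:Holder} and Proposition~\ref{prop:kernel}\ref{K:Holder} show that this seminorm is finite and that
\begin{equation}\label{eq:gens}
[k(z,\cdot)-k(z',\cdot)]\lesssim 1,\quad [h_z(o,\cdot)]\lesssim 1,\qquad z,z'\in Z(o,x).
\end{equation}
Note that $h_z(o,\cdot)$ does belong to $P(o,x)$.

On $P_0(o,x)=\{p\in P(o,x)\colon p(x)=0\}$, the seminorm $[\,\cdot\,]$ is a norm that dominates the supremum norm. As the dimension is bounded, the John ellipsoid of its unit ball provides a Hilbert norm $\abs{\,\cdot\,}_2$ with
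\[
2[p]\le\abs{p}_2\lesssim[p],\quad p\in P_0(o,x).
\]
The John ellipsoid is unique, so $G$ respects these norms.

Under the hypotheses of Lemma~\ref{lem:nest}, the formula $Sp=(p-p(x'))|_{Y(o',x')}$ defines an operator $S\colon P_0(o,x)\to P_0(o',x')$ whose norm, relative to the Hilbert norms, satisfies
\begin{equation}\label{eq:S}
\norm{S}\le C_1e^{-\varepsilon\rho(x,x')},
\end{equation}
where $C_1$ depends only on $X$. Fix an integer $L_0\ge 8\delta$ with $C_1e^{-\varepsilon L_0}\le 1/4$, put $L=L_0+3\delta$, and write
\[
(o',x')\prec(o,x)\quad\text{if}\quad(o|x')_x\le\delta\ \text{ and }\ (o'|x)_{x'}\ge L_0.
\]
In this case, $\rho(x,x')\ge L_0$ and $\norm{S}\le 1/4$. From now on we omit the symbol of restriction.

In order to exponentiate $k$ we pass to analytic functions of the elements of $P_0(o,x)$. Let $P_0(o,x)^{\otimes n}$ be the Hilbert tensor power, and let $\bm{m}_n$ be the linear map on it with $\bm{m}_n(p_1\otimes\dots\otimes p_n)=p_1\cdots p_n$. For $n=0$, this is the embedding of $\CC$ as the constants. Evaluations have norm at most $1/2$ on $P_0(o,x)$, so $\abs{\bm{m}_n(T)(y)}\le 2^{-n}\abs{T}_2$. Hence the functions
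\[
\varphi=\sum_{n=0}^\infty\bm{m}_n(T_n),\qquad T_n\in P_0(o,x)^{\otimes n},\quad\sum_{n=0}^\infty\abs{T_n}_2^2<\infty,
\]
with the quotient norm $\norm{\varphi}=\inf(\sum_n\abs{T_n}_2^2)^{1/2}$, form a Hilbert space $A(o,x)$ of functions on $Y(o,x)$.

The next lemma is the squeezing step. The norm of $A(o,x)$ lies between an $\ell_\infty$-norm and an $\ell_1$-norm of the homogeneous components, and restriction is bounded from the former to the latter. This smoothing effect of contractions on analytic functions is familiar from the theory of transfer operators \cite{Ruelle}.

\begin{lemma}\label{lem:analytic}
Let $\varphi\in A(o,x)$.
\begin{enumerate}[label=(\roman*), leftmargin=*, widest=ii]
\item\label{An:mult} We have $\sup\abs{\varphi}\le 2\norm{\varphi}$, $\norm{1}\le 1$, and $\norm{p\varphi}\le\abs{p}_2\norm{\varphi}$ for $p\in P_0(o,x)$.
\item\label{An:res} If $(o',x')\prec(o,x)$, then $\varphi\in A(o',x')$ and
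\[
\norm{\varphi-\varphi(x')}_{A(o',x')}\lesssim e^{-\varepsilon\rho(x,x')}\norm{\varphi}_{A(o,x)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part~\ref{An:mult} follows from the definition, since $p\,\bm{m}_n(T)=\bm{m}_{n+1}(p\otimes T)$. Given $T\in P_0(o,x)^{\otimes n}$ and $I\subseteq\{1,\dots,n\}$, let $T^I$ be obtained by applying $S$ to the factors in $I$ and evaluating the other factors at $x'$. On $Y(o',x')$ we have $p=p(x')+Sp$, and so
\[
\bm{m}_n(T)-\bm{m}_n(T)(x')=\sum_{I\ne\emptyset}\bm{m}_{\abs{I}}(T^I),\qquad\abs{T^I}_2\le\norm{S}^{\abs{I}}2^{\abs{I}-n}\abs{T}_2.
\]
Therefore, for any representation $\varphi=\sum_n\bm{m}_n(T_n)$,
\begin{align*}
\norm{\varphi-\varphi(x')}_{A(o',x')}
&\le\sum_{n=1}^\infty\left(\left(\tfrac12+\norm{S}\right)^n-2^{-n}\right)\abs{T_n}_2\\
&\le\norm{S}\sum_{n=1}^\infty n\left(\tfrac34\right)^{n-1}\abs{T_n}_2\le 16\norm{S}\sup_n\abs{T_n}_2.
\end{align*}
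We conclude with \eqref{eq:S}.
\end{proof}

Since the rest of the construction will be applied to two different kernels, we isolate the properties it requires. Given $0<t\le 1$, put
\[
\gamma(n)=e^{-\varepsilon n}+te^{-tn},\quad n\ge 0.
\]
Notice that $\sum_n\gamma(n)$ is bounded independently of $t$. Given a $G$-invariant kernel $K\colon X\times X\to\CC\setminus\{0\}$, put $K_{w,x}=K(w,\cdot)/K(w,x)$, so that
\begin{equation}\label{eq:rescale}
K_{w,x}=K_{w,x}(x')\,K_{w,x'},\quad w,x,x'\in X.
\end{equation}
We say that $K$ is \emph{$(t,C_0)$-admissible} if there are Hilbert spaces $(E(o,x),\norm{\cdot}_{o,x})$ of functions on $Y(o,x)$, $o$, $x\in X$, such that each $g\in G$ carries $E(o,x)$ isometrically onto $E(go,gx)$, and the following hold.
\begin{enumerate}[label=(A\arabic*), leftmargin=*]
\item\label{A1} $\abs{p(y)}\le C_0e^{-t\rho(x,y)}\norm{p}_{o,x}$ for $p\in E(o,x)$ and $y\in Y(o,x)$.
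\item\label{A2} If $w\in Z(o,x)$, then $K_{w,x}\in E(o,x)$, $\norm{K_{w,x}}_{o,x}\le C_0$, and
\[
\norm{K_{w,x}-K_{o,x}}_{o,x}\le C_0t.
\]
\item\label{A3} If $(o',x')\prec(o,x)$ and $p\in E(o,x)$, then $p\in E(o',x')$ and
\[
\norm{p-p(x')K_{o',x'}}_{o',x'}\le C_0\,\gamma(\rho(x,x'))\norm{p}_{o,x}.
\]
\item\label{A4} $\abs{K_{o,x}(y)-1}\le C_0t$ whenever $\rho(x,y)\le 3L$.
\end{enumerate}

\begin{lemma}\label{lem:admissible}
Let $\Rea\zeta>0$, $t=\min\{1,\Rea\zeta\}$ and $\abs{\zeta}\le Mt$. Then $K=e^{-\zeta k}$ is $(t,C_0)$-admissible, where $C_0$ depends only on $X$ and $M$.
\end{lemma}

\begin{proof}
Let $E(o,x)=K_{o,x}\,A(o,x)$, with $\norm{\varphi K_{o,x}}_{o,x}=\norm{\varphi}_{A(o,x)}$. Proposition~\ref{prop:kernel}\ref{K:Lip} gives \ref{A4}. Proposition~\ref{prop:kernel}\ref{K:Holder}, with $z=o$ and $z'=y'=x$, shows that $k(o,y)-k(o,x)-k(x,y)$ is bounded for $y\in Y(o,x)$. Hence $\abs{K_{o,x}(y)}\lesssim_M e^{-t\rho(x,y)}$, and \ref{A1} follows.

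If $w\in Z(o,x)$, then $K_{w,x}=e^{-\zeta q}K_{o,x}$, where
\[
q=k(w,\cdot)-k(o,\cdot)-k(w,x)+k(o,x)\in P_0(o,x).
\]
By \eqref{eq:gens}, $\abs{q}_2\lesssim 1$. By Lemma~\ref{lem:analytic}\ref{An:mult}, multiplication by $e^{-\zeta q}-1$ has norm at most $e^{\abs{\zeta}\abs{q}_2}-1\lesssim_M t$ on $A(o,x)$. This proves \ref{A2}.

Finally, let $(o',x')\prec(o,x)$ and $p=\varphi K_{o,x}$. Since $o\in Z(o',x')$, we have $K_{o,x'}=e^{-\zeta q}K_{o',x'}$ for some $q\in P_0(o',x')$ with $\abs{q}_2\lesssim 1$. By \eqref{eq:rescale},
\[
p-p(x')K_{o',x'}=K_{o,x}(x')\left(\varphi-\varphi(x')+(e^{-\zeta q}-1)\varphi\right)K_{o',x'}.
\]
By Lemma~\ref{lem:analytic}, the norm of this function in $E(o',x')$ is $\lesssim_M e^{-tn}(e^{-\varepsilon n}+t)\norm{p}_{o,x}$, where $n=\rho(x,x')$. This proves \ref{A3}.
\end{proof}

Until the end of the proof of Theorem~\ref{thm:space}, $K$ is a $(t,C_0)$-admissible kernel. Constants may depend on $C_0$, but not on $t$. We will use the seminorm
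\[
\dev{p}_{o,x}=\norm{p-p(x)K_{o,x}}_{o,x}+t\abs{p(x)},\quad p\in E(o,x),
\]
which gives the small weight $t$ to the direction of $K_{o,x}$. By \ref{A1}, \ref{A2} and \ref{A4},
\begin{gather}
\norm{p}_{o,x}\approx\dev{p}_{o,x}+\abs{p(x)},\label{eq:F1}\\
\abs{p(y)-p(x)}\lesssim\dev{p}_{o,x},\quad y\in Y(o,x)\cap B(x,3L).\label{eq:F2}
\end{gather}
Moreover, if $(o',x')\prec(o,x)$, then
\begin{equation}\label{eq:F3}
\begin{gathered}
\norm{p}_{o',x'}\lesssim\norm{p}_{o,x},\qquad
\dev{p}_{o',x'}\lesssim\gamma(\rho(x,x'))\norm{p}_{o,x},\\
\dev{p}_{o',x'}\lesssim\dev{p}_{o,x}.
\end{gathered}
\end{equation}
The first two estimates follow from \ref{A1}--\ref{A3}. To get the third, apply the second to $p-p(x)K_{o,x}$, and observe that $\dev{K_{o,x}}_{o',x'}\lesssim t$ by \eqref{eq:rescale}, \ref{A1} and \ref{A2}, because $o\in Z(o',x')$.

We now glue the local spaces. Fix a base point $o$, and write $\abs{x}=\rho(o,x)$. An \emph{$o$-section} is a family $\pp=(p_x)_{x\in X}$ with $p_x\in E(o,x)$. Its \emph{trace} is the function $f(x)=p_x(x)$. We add a symbol $*$ to the index set, and put $p_*=f(o)K_{o,o}$. By \eqref{eq:rescale}, $p_*$ is a multiple of $K_{o,x}$ for every $x$. The \emph{$o$-predecessors} of a vertex $x$ are
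\begin{itemize}[leftmargin=*]
\item the vertices $u\in B(x,3L)$ with $(o,x)\prec(o,u)$, and
\item the symbol $*$, provided that $\abs{x}\le 3L$.
\end{itemize}
The \emph{energy} of $\pp$ is
\[
\EB(\pp)=t\abs{f(o)}^2+\sum_{x\in X}\eta(x)^2,\quad\text{where}\quad\eta(x)^2=\sum_u\norm{p_x-p_u}_{o,x}^2,
\]
and $u$ runs over the $o$-predecessors of $x$.

If $\abs{x}\ge L$, choose a vertex $a(x)$ at distance $L$ from $x$ on a geodesic $[o,x]$. If $\abs{x}<L$, put $a(x)=*$. In both cases, $a(x)$ is an $o$-predecessor of $x$ and of every neighbor of $x$. For $1\le i\le\abs{x}/L$, the iterate $a^i(x)$ lies on a geodesic $[o,x]$, and $(o,x)\prec(o,a^i(x))$. On $Y(o,x)$ we have
\begin{equation}\label{eq:tele}
p_x=p_*+\sum_{0\le i\le\abs{x}/L}\left(p_{a^i(x)}-p_{a^{i+1}(x)}\right).
\end{equation}
This identity yields an inequality of Hardy type along tubes.

\begin{lemma}\label{lem:Hardy}
Let $\pp$ be an $o$-section of finite energy with trace $f$, and set
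\[
\omega(x)=\dev{p_x}_{o,x}+\max_{y\sim x}\abs{f(y)-f(x)},\quad x\in X.
\]
Then,
\begin{enumerate}[label=(\roman*), leftmargin=*, widest=ii]
\item\label{H:point} $f\in c_0(X)$, and $t\abs{f(x)}^2\lesssim\EB(\pp)$ for every $x\in X$; and
\item\label{H:tube} $\sum_{x\in N_r(o,o')}\omega(x)^2\lesssim_r\EB(\pp)$ for every $o'\in X$ and $r\ge 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{A1} and \ref{A2}, $\abs{p_*(x)}\lesssim e^{-t\abs{x}}\abs{f(o)}$. Also, $\dev{p_*}_{o,x}=t\abs{p_*(x)}$. Applying \ref{A1}, \eqref{eq:F1} and \eqref{eq:F3} to the terms of \eqref{eq:tele}, we obtain
\begin{align}
\abs{f(x)}&\lesssim e^{-t\abs{x}}\abs{f(o)}+\sum_{0\le i\le\abs{x}/L}e^{-tLi}\,\eta(a^i(x)),\label{eq:value}\\
\dev{p_x}_{o,x}&\lesssim te^{-t\abs{x}}\abs{f(o)}+\sum_{0\le i\le\abs{x}/L}\gamma(Li)\,\eta(a^i(x)).\label{eq:dev}
\end{align}
Since $\eta\in\ell_2(X)\subseteq c_0(X)$, \eqref{eq:value} and dominated convergence give $f\in c_0(X)$. The estimate in \ref{H:point} follows from \eqref{eq:value} and the Cauchy--Schwarz inequality, as $\sum_ie^{-2ti}\lesssim 1/t$.

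The tube $N=N_r(o,o')$ meets each sphere centered at $o$ in $\lesssim_r 1$ points. In particular, the fibers of $a^i$ in $N$ have $\lesssim_r 1$ points. By \eqref{eq:dev} and Minkowski's inequality,
\[
\Big(\sum_{x\in N}\dev{p_x}_{o,x}^2\Big)^{1/2}\lesssim_r t^{1/2}\abs{f(o)}+\norm{\eta}_2\sum_{i=0}^\infty\gamma(Li)\lesssim\EB(\pp)^{1/2}.
\]
If $y\sim x$, then $y\in Y(o,x)$, and $u=a(x)$ is a predecessor of both $x$ and $y$. By \ref{A1} and \eqref{eq:F2},
\begin{align*}
\abs{f(y)-f(x)}&\le\abs{(p_y-p_u)(y)}+\abs{(p_u-p_x)(y)}+\abs{p_x(y)-p_x(x)}\\
&\lesssim\eta(y)+\eta(x)+\dev{p_x}_{o,x}.
\end{align*}
This gives \ref{H:tube}.
\end{proof}

By \eqref{eq:tele}, each map $\pp\mapsto p_x\in E(o,x)$ is bounded with respect to $\EB^{1/2}$. By Fatou's lemma, the $o$-sections of finite energy form a Hilbert space with norm $\EB^{1/2}$, and those with null trace form a closed subspace. So the traces form a Hilbert space $H_o\subseteq c_0(X)$ with norm
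\[
\norm{f}_o=\inf\{\EB(\pp)^{1/2}\colon\pp\text{ is an $o$-section with trace }f\}.
\]
The energy does not involve the choice of the map $a$, and therefore
\begin{equation}\label{eq:equiv}
\norm{f\circ g}_o=\norm{f}_{go},\quad g\in G.
\end{equation}
The central step in the proof of Theorem~\ref{thm:Main} is that the base point is immaterial.

\begin{theorem}\label{thm:space}
The space $H=H_o$ does not depend on $o$. For all $f\in H$, all $o$, $o'\in X$ and all $g\in G$,
\[
\norm{f}_{o'}\lesssim\norm{f}_o,\qquad\norm{f\circ g}_o\lesssim\norm{f}_o,\qquad\norm{K(o',\cdot)}_o\lesssim t^{1/2}\abs{K(o',o')}.
\]
The constants depend only on $X$ and $C_0$.
\end{theorem}

\begin{proof}
The second estimate follows from the first and \eqref{eq:equiv}. The third also follows from the first, because the $o'$-section all of whose entries are restrictions of $K(o',\cdot)$ has energy $t\abs{K(o',o')}^2$. So, given an $o$-section $\pp$ of finite energy with trace $f$, we must find an $o'$-section $\pp'$ with trace $f$ and $\EB(\pp')\lesssim\EB(\pp)$.

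The symbols $\abs{x}$, $a$, $\eta$ and $\omega$ will refer to $o$ and $\pp$, and $\eta'$ to $o'$ and $\pp'$. Put $\sigma(x)=(o|o')_x$, so that $\sigma(x)\le\min\{\abs{x},\rho(o',x)\}$. Observe that
\begin{equation}\label{eq:claim}
\sigma(x)>3L,\quad(o|x)_v\le\delta,\quad\abs{x}-\abs{v}\ge L-2\delta\implies(o',x)\prec(o,v).
\end{equation}
Indeed, $(o|v)_x\ge\abs{x}-\abs{v}\ge L-2\delta$, and \eqref{eq:hyp} gives $(o'|v)_x\ge L-3\delta=L_0$. This applies to $v=a^i(x)$ for $1\le i\le\abs{x}/L$. Hence we may define
\[
p'_x=\begin{cases}f(x)K_{o',x}&\text{if }\sigma(x)\le 3L,\\ p_{a(x)}+\left(f(x)-p_{a(x)}(x)\right)K_{o',x}&\text{if }\sigma(x)>3L.\end{cases}
\]
This is an $o'$-section with trace $f$. If $\sigma(x)\le 3L$, then $\dev{p'_x}_{o',x}=t\abs{f(x)}\le\omega(x)$. If $\sigma(x)>3L$, then \ref{A1}, \ref{A2} and \eqref{eq:F3} give
\begin{gather}
\norm{p'_x-p_{a(x)}}_{o',x}\lesssim\abs{(p_x-p_{a(x)})(x)}\lesssim\eta(x),\label{eq:close}\\
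\dev{p'_x}_{o',x}\le\dev{p_{a(x)}}_{o',x}+t\abs{f(x)}\lesssim\omega(a(x))+\omega(x).\label{eq:small}
\end{gather}
We estimate $\eta'(x)$ in two cases.

\smallskip\noindent
\emph{Case 1: $\sigma(x)>6L$.} Here $*$ is not an $o'$-predecessor of $x$. Let the vertex $u$ be one. Then $\sigma(u)>3L$ and $(o'|x)_u\le\delta$, so $(o|x)_u\le 2\delta$ by \eqref{eq:hyp}. Put $v=a(u)$. We have
\[
\abs{x}\ge(x|u)_o\ge\abs{u}-2\delta=\abs{v}+L-2\delta.
\]
Since $(u|v)_o=\abs{v}$, \eqref{eq:hyp} gives $(x|v)_o\ge\abs{v}-\delta$, that is, $(o|x)_v\le\delta$. By \eqref{eq:claim}, $(o',x)\prec(o,v)$.

Let $j$ be the least positive integer for which $b=a^j(x)$ satisfies $\abs{b}\le\abs{v}-L$. Since $\rho(x,v)\le 4L$ and $\abs{x}>6L$, it exists, $j\le 5$, and $\abs{b}>\abs{v}-2L$. By \eqref{eq:hyp}, $(v|b)_o\ge\min\{(v|x)_o,(x|b)_o\}-\delta=\abs{b}-\delta$. Hence,
\[
(o|v)_b\le\delta,\qquad(o|b)_v\ge\abs{v}-\abs{b}\ge L,\qquad\rho(v,b)\le 2L+2\delta\le 3L.
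\]
In other words, $b$ is an $o$-predecessor of $v$. On $Y(o',x)$ we write
\[
p'_x-p'_u=(p'_x-p_{a(x)})+\sum_{i=1}^{j-1}(p_{a^i(x)}-p_{a^{i+1}(x)})+(p_b-p_v)+(p_v-p'_u).
\]
We have $(o',x)\prec(o,a^i(x))$, $(o',x)\prec(o,v)$ and $(o',x)\prec(o',u)$. So, by \eqref{eq:F3} and \eqref{eq:close},
\[
\norm{p'_x-p'_u}_{o',x}\lesssim\eta(x)+\sum_{i=1}^{j-1}\eta(a^i(x))+\eta(v)+\eta(u).
\]
As $x$ has a bounded number of predecessors, $\eta'(x)\lesssim\sum_{y\in B(x,4L)}\eta(y)$.

\smallskip\noindent
\emph{Case 2: $\sigma(x)\le 6L$.} If the vertex $u$ is an $o'$-predecessor of $x$, then \eqref{eq:F1}, \eqref{eq:F2} and \eqref{eq:F3} give
\begin{align*}
\norm{p'_x-p'_u}_{o',x}&\lesssim\dev{p'_x}_{o',x}+\dev{p'_u}_{o',x}+\abs{f(x)-p'_u(x)}\\
&\lesssim\dev{p'_x}_{o',x}+\dev{p'_u}_{o',u}+\abs{f(x)-f(u)}.
\end{align*}
If $*$ is an $o'$-predecessor of $x$, then $\rho(o',x)\le 3L$ and $p'_*=f(o')K_{o',o'}(x)K_{o',x}$. By \eqref{eq:F1} and \ref{A4},
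\[
\norm{p'_x-p'_*}_{o',x}\lesssim\dev{p'_x}_{o',x}+t\abs{f(o')}+\abs{f(x)-f(o')}.
\]
We bound the seminorms by means of \eqref{eq:small} and the line preceding \eqref{eq:close}, and the increments of $f$ by summing $\omega$ along a geodesic issuing from $x$. This gives $\eta'(x)\lesssim\sum_{y\in B(x,4L)}\omega(y)$. Notice that $B(x,4L)\subseteq N_{10L}(o,o')$.

\smallskip
Combining both cases with Lemma~\ref{lem:Hardy}, we obtain
\[
\EB(\pp')\lesssim t\abs{f(o')}^2+\sum_{y\in X}\eta(y)^2+\sum_{y\in N_{10L}(o,o')}\omega(y)^2\lesssim\EB(\pp).\qedhere
\]
\end{proof}

It remains to identify the restriction of $H$ to a geodesic. For $u=(u_n)_{n\in\ZZ}\in\ell_2(\ZZ)$, put
\[
Q_t(u)=\sum_{n\in\ZZ}\left(\abs{u_{n+1}-u_n}^2+t^2\abs{u_n}^2\right).
\]

\begin{proposition}\label{prop:trace}
Let $0<t\le 1$, and let $H$ be built from $K=e^{-tk}$ and the spaces in the proof of Lemma~\ref{lem:admissible}. Let $(x_n)_{n=0}^m$ be a geodesic and $o=x_0$. The following hold, with constants that depend only on $X$.
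\begin{enumerate}[label=(\roman*), leftmargin=*, widest=ii]
\item\label{T:res} For each $f\in H$ there is $u\in\ell_2(\ZZ)$ with $u_n=f(x_n)$ for $0\le n\le m$, and $Q_t(u)\lesssim\norm{f}_o^2$.
\item\label{T:ext} For each $u\in\ell_2(\ZZ)$ there is $f\in H$ with $f(x_n)=u_n$ for $0\le n\le m$, and $\norm{f}_o^2\lesssim Q_t(u)$.
\end{enumerate}
\end{proposition}

\begin{proof}
To prove \ref{T:res}, set $u_{-n}=e^{-tn}f(x_0)$ and $u_{m+n}=e^{-tn}f(x_m)$ for $n\ge 1$. These tails contribute $\lesssim t\abs{f(x_0)}^2+t\abs{f(x_m)}^2$ to $Q_t(u)$, and Lemma~\ref{lem:Hardy} applies.

To prove \ref{T:ext}, put $\sigma(y)=(o|x_m)_y$, $\theta(y)=(y|x_m)_o=\abs{y}-\sigma(y)$, and $n(y)=\lfloor\theta(y)\rfloor$. By \eqref{eq:hyp} and \eqref{eq:mono},
\begin{equation}\label{eq:proj}
\min\{n,\theta(y)\}-\delta\le(x_n|y)_o\le\theta(y),\quad 0\le n\le m.
\end{equation}
It follows that
\begin{equation}\label{eq:projbis}
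(o|x_n)_y\ge\sigma(y),\qquad\rho(x_n,y)\le\abs{n-\theta(y)}+\sigma(y)+2\delta.
\end{equation}
Let $\chi_n=h_{x_n}(o,\cdot)$ for $0\le n\le m$, and $\chi_{m+1}=0$. By \eqref{eq:proj} and \eqref{eq:h}, $\chi_n(y)=1$ if $n\le\theta(y)$, and $\chi_n(y)=0$ if $n>\theta(y)+5\delta$. So the functions $\psi_n=\chi_n-\chi_{n+1}$, $0\le n\le m$, add up to $1$, and $\psi_n(y)=0$ unless $\abs{n-\theta(y)}\le 5\delta$. Define
\[
F=\sum_{n=0}^mu_n\,\psi_n\,K_{x_n,x_n},\qquad
p_x=\begin{cases}u_{n(x)}K_{o,x}&\text{if }\sigma(x)\le 3L,\\ F&\text{if }\sigma(x)>3L.\end{cases}
\]
If $\sigma(x)>3L$, then every $x_n$ belongs to $Z(o,x)$, by \eqref{eq:projbis} and \eqref{eq:behind}. By \eqref{eq:gens} and Lemma~\ref{lem:analytic}\ref{An:mult}, multiplication by $\psi_n$ then has norm $\lesssim 1$ on $E(o,x)$. By \ref{A2}, $F\in E(o,x)$. Thus $\pp$ is an $o$-section. Its trace takes the value $u_n$ at $x_n$, and $\eta(x)=0$ if $\sigma(x)>6L$.

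Fix $x$ with $\sigma(x)\le 6L$, and set
\[
D=\sum_{\abs{n-n(x)}\le 4L}\left(\abs{u_n-u_{n(x)}}+t\abs{u_n}\right).
\]
We claim that
\begin{equation}\label{eq:local}
\norm{p_v-u_{n(x)}K_{o,v}}_{o,v}\lesssim D,\quad v\in B(x,3L).
\end{equation}
This is clear if $\sigma(v)\le 3L$. Suppose that $\sigma(v)>3L$. For $y\in Y(o,v)$ we have $(v|y)_o\ge\abs{v}-2\delta>\theta(v)+\delta$, so $\abs{\theta(y)-\theta(v)}\le\delta$ by \eqref{eq:hyp}. Hence, on $Y(o,v)$,
\[
F-u_{n(x)}K_{o,v}=\sum_{\substack{0\le n\le m\\ \abs{n-\theta(v)}\le 6\delta}}\psi_n\left(u_nK_{x_n,x_n}-u_{n(x)}K_{o,v}\right).
\]
The indices in this sum satisfy $\abs{n-n(x)}\le 4L$ and, by \eqref{eq:projbis}, $\rho(x_n,v)\le 10L$. By Proposition~\ref{prop:kernel}\ref{K:Lip}, $\abs{K_{x_n,x_n}(v)-1}\lesssim t$. By \eqref{eq:rescale} and \ref{A2}, $\norm{K_{x_n,x_n}-K_{o,v}}_{o,v}\lesssim t$. This proves \eqref{eq:local}.

By \eqref{eq:rescale} and \ref{A4}, $\norm{K_{o,v}-K_{o,x}}_{o,x}\lesssim t$ for $v\in B(x,3L)$. Together with \eqref{eq:local} and \eqref{eq:F3}, this gives $\norm{p_v-u_{n(x)}K_{o,x}}_{o,x}\lesssim D$ when $v=x$ and when the vertex $v$ is a predecessor of $x$. The same bound holds for $p_*=u_0K_{o,o}$ if $\abs{x}\le 3L$. So $\eta(x)\lesssim D$. By \eqref{eq:projbis}, the map $x\mapsto n(x)$ has fibers of bounded size in $N_{6L}(o,x_m)$. Consequently,
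\[
\EB(\pp)\lesssim t\abs{u_0}^2+Q_t(u)\le 2Q_t(u),
\]
where we have used that $\abs{u_0}^2\le 2\norm{u}_2\norm{(u_{n+1}-u_n)_n}_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $t=\min\{1,\Rea\zeta\}$, and let $H$ be the space that Lemma~\ref{lem:admissible} and Theorem~\ref{thm:space} attach to $K=e^{-\zeta k}$, with the norm given by a fixed base point. Let $\XX_\zeta=H^*$, so that $\XX_\zeta^*=H$, and define
\[
\langle\pi_\zeta(g)\xi,f\rangle=\langle\xi,f\circ g\rangle,\quad
\langle\Phi_\zeta(x),f\rangle=t^{1/2}f(x),\quad
\Psi_\zeta(y)=t^{-1/2}K(y,\cdot).
\]
Part~\ref{M:coef} is clear. Since $\abs{K}\le 1$, \ref{M:bound} follows from Theorem~\ref{thm:space} and Lemma~\ref{lem:Hardy}\ref{H:point}. The vectors $\Phi_\zeta(x)$ separate the points of $H$, so they span a dense subspace of $\XX_\zeta$. As $H\subseteq c_0(X)$ and $\abs{\pi_\zeta}<\infty$, \ref{M:c0} holds. Finally, by Theorem~\ref{thm:space}, Proposition~\ref{prop:trace} and Plancherel's theorem,
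\begin{align*}
\Big\lVert\sum_{n=0}^mc_n\Phi_t(x_n)\Big\rVert^2
&\approx t\sup_{Q_t(u)\le 1}\Big\lvert\sum_{n=0}^mc_nu_n\Big\rvert^2\\
&=\int_{-1/2}^{1/2}\Big\lvert\sum_{n=0}^mc_n\tau_n(s)\Big\rvert^2\frac{t}{t^2+\abs{1-\tau_1(s)}^2}\,ds.
\end{align*}
Since $\abs{1-\tau_1(s)}\approx\abs{s}$, this is \ref{M:trig}.
\end{proof}

\section{$M_d$-multipliers of hyperbolic groups}\label{sect:Md}\noindent
We pass from Theorem~\ref{thm:Main} to finitely supported functions by analytic continuation, a device used for Herz--Schur multipliers in \cite{PS,Valette,GH} and for $M_d$-multipliers in \cite{V1}.

Given a discrete group $\Gamma$ and $C\ge 1$, let $B_C(\Gamma)$ be the space of all coefficients $\varphi=\langle\pi(\cdot)v,w\rangle$ with $\abs{\pi}\le C$, normed by the infimum of $\norm{v}\,\norm{w}$. We have $\norm{\varphi}_\infty\le C\norm{\varphi}_{B_C}$. Direct sums of representations show that $B_C(\Gamma)$ is a Banach space, and ultraproducts show that its closed balls are closed under pointwise convergence. The regular representation shows that it contains $\ell_2(\Gamma)$ contractively.

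\begin{proof}[Proof of Theorem~\ref{thm:Md}]
Fix $o\in X$, and put $\phi_\zeta(g)=e^{-\zeta k(go,o)}$ for $g\in\Gamma$. The balls of $X$ grow at most exponentially, the stabilizer of $o$ is finite, and $k\ge\rho$. So there is $T\ge 1$ such that $\phi_\zeta\in\ell_2(\Gamma)$ whenever $\Rea\zeta>T$. Consider the connected open set
\[
\Omega=\{\zeta\in\CC\colon\abs{\Ima\zeta}<\Rea\zeta<T+1\}.
\]
By Theorem~\ref{thm:Main} with $M=2(T+1)$, there is $C_2\ge 1$ such that $\zeta\mapsto\phi_\zeta$ is a bounded map from $\Omega$ into $B=B_{C_2}(\Gamma)$.

This map is holomorphic. Indeed, it is holomorphic at each $g$. By Cauchy's formula, its Taylor coefficients at a point of $\Omega$ are pointwise limits of Riemann sums. Hence they belong to $B$ and satisfy Cauchy's estimates in norm, and the Taylor series converges in $B$.

Let $B_0$ be the closure in $B$ of the finitely supported functions. The induced holomorphic map from $\Omega$ into $B/B_0$ vanishes where $\Rea\zeta>T$, and therefore it vanishes identically. Pick, for each $n\in\NN$, a finitely supported $\varphi_n$ with $\norm{\varphi_n-\phi_{1/n}}_B\le 1/n$. Then $(\varphi_n)_{n=1}^\infty$ is bounded in $B$ and converges pointwise to $1$. This gives the first assertion. The bound for $\norm{\varphi_n}_{M_d}$ follows from
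\[
\varphi_n(g_1\cdots g_d)=\langle\sigma_n(g_1)\cdots\sigma_n(g_d)v_n,w_n\rangle.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectral}]
Let $X$ be a Cayley graph of $\Gamma$, and restrict $\pi_t$, $0<t\le 1$, to $\Gamma$. These representations have a common bound. By Theorem~\ref{thm:Main}\ref{M:c0}, they have no nonzero invariant vectors. By Theorem~\ref{thm:Main}\ref{M:trig}, $\norm{\Phi_t(o)}\approx 1$, and $\norm{\Phi_t(x)-\Phi_t(y)}\lesssim t^{1/2}$ if $x\sim y$. So $v=\Phi_t(o)/\norm{\Phi_t(o)}$ satisfies $\norm{\pi_t(g)v-v}\lesssim t^{1/2}\rho(o,go)$, and it suffices to take $t$ small.
\end{proof}

We now turn to the word length.

\begin{proof}[Proof of Theorem~\ref{thm:Word}]
In \ref{W:yes}, the case $\lambda=0$ is given by the action of $G$ on $\ell_2(X)$. Let $0<\abs{\lambda}<1$, $K=\lambda^\rho$ and $t=\min\{1,-\log\abs{\lambda}\}$. We have $K_{w,x}=\lambda^{\beta_{w,x}}$. If $w\in Z(o,x)$, then $Y(o,x)\subseteq Y_{3\delta}(w,x)$. So, by Lemma~\ref{lem:types}, the restrictions to $Y(o,x)$ of the functions $K_{w,x}$, $w\in Z(o,x)$, form a set $\mathcal{K}(o,x)$ of bounded cardinality. Let $E(o,x)$ be its span, normed as a quotient of $\ell_2(\mathcal{K}(o,x))$.

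We check that $K$ is $(t,C_0)$-admissible for some $C_0$ that depends on $\lambda$. Condition \ref{A1} holds because $\beta_{w,x}(y)\ge\rho(x,y)-6\delta$ for $w\in Z(o,x)$ and $y\in Y(o,x)$. Conditions \ref{A2} and \ref{A4} hold because $C_0$ may absorb the factor $1/t$. If $(o',x')\prec(o,x)$, then \eqref{eq:rescale} and Lemma~\ref{lem:nest} give
\[
\norm{p}_{o',x'}+\abs{p(x')}\lesssim_\lambda e^{-t\rho(x,x')}\norm{p}_{o,x}\le t^{-1}\gamma(\rho(x,x'))\norm{p}_{o,x},
\]
and \ref{A3} follows. By Theorem~\ref{thm:space}, $G$ acts by a uniformly bounded representation on a Hilbert space of functions $H$ that contains $K(o,\cdot)$ and has bounded evaluations. Then $g\mapsto K(o,go)$ is a coefficient of the dual representation.

To prove \ref{W:no}, let $\Gamma$ be freely generated by $s_1$, $s_2$ and $s_3$, with usual length $l$. Take as generators all elements $g$ with $1\le l(g)\le 4$, so that $\abs{g}=\lceil l(g)/4\rceil$. Put $\varphi(g)=r^{\abs{g}}$. Let $W$ be the set of the $2^n$ positive words of length $n$ in $s_1$ and $s_2$, with the ultrametric $\iota(u,v)=l(u^{-1}v)/2$. If $u$, $v$, $u'$, $v'\in W$, then
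\[
\varphi\left(u^{-1}\cdot vs_3(v')^{-1}\cdot u'\right)=r^{\lfloor(i+j)/2\rfloor+1},\quad i=\iota(u,v),\ j=\iota(u',v').
\]

For $0\le i\le n$, let $E_i$ and $R_i$ be the operators on $\ell_2(W)$ that average over the balls and over the spheres of radius $i$, respectively. The $E_i$ form a decreasing sequence of orthogonal projections. We have $R_0=E_0$, and $R_i=2E_i-E_{i-1}$ for $i\ge 1$. On a joint eigenvector, the operators $R_0,\dots,R_n$ therefore have as eigenvalues a string of ones, followed by at most one entry $-1$ and then by zeros. Hence the symmetric matrix $U=\sum_{i=0}^n(-1)^iR_i$ has norm at most $2$. Each $R_i$ is stochastic and supported on $\{\iota=i\}$, so
\begin{align*}
\Sigma_n&:=4^{-n}\sum_{u,v,u',v'\in W}U(u,v)\,U(u',v')\,\varphi\left(u^{-1}\cdot vs_3(v')^{-1}\cdot u'\right)\\
&=\sum_{i,j=0}^n(-1)^{i+j}r^{\lfloor(i+j)/2\rfloor+1}.
\end{align*}

Suppose that $\varphi(g_1g_2g_3)=\xi_1(g_1)\xi_2(g_2)\xi_3(g_3)$. The maps $\xi_1$ and $\xi_3$ take values in Hilbert spaces. By the Cauchy--Schwarz inequality,
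\[
\sum_{v\in W}\Big\lVert\sum_{u\in W}U(u,v)\,\xi_1(u^{-1})\Big\rVert\le 2^n\norm{U}\sup_g\norm{\xi_1(g)},
\]
and the same estimate holds for $\xi_3$. Hence $\abs{\Sigma_n}\le 4\norm{\varphi}_{M_3}$. On the other hand,
\[
\lim_n\Sigma_n=\sum_{m=0}^\infty(-1)^m(m+1)r^{\lfloor m/2\rfloor+1}=-\sum_{q=0}^\infty r^{q+1}=-\frac{r}{1-r}.\qedhere
\]
\end{proof}

\section{Conditionality parameters of orbits}\label{sect:Power}\noindent
The weights in Theorem~\ref{thm:Main}\ref{M:trig} can be superposed to produce power weights. Thanks to the common bound, the resulting direct sum of representations is still uniformly bounded. We first state the known facts that we will use.

\begin{theorem}\label{thm:Ans}
Let $0<\alpha<1$.
\begin{enumerate}[label=(\roman*), leftmargin=*, widest=iii]
\item \textup{(\cite{Babenko})} The trigonometric system, in its natural order, is a Schauder basis of $\HH_{-\alpha}$.
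\item \textup{(\cite[Theorem 1.3]{Ansorena})} This basis is $r$-Besselian if and only if $r\ge 2$, and it is $q$-Hilbertian if and only if $q\le 2/(1+\alpha)$.
\item \textup{(\cite[Lemma 3.7]{GW})} $\norm{\sum_{n=-m}^m\tau_n}_{\HH_{-\alpha}}\approx_\alpha m^{(1+\alpha)/2}$ for $m\in\NN$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:Power}]
Let $t_j=2^{-j}$ for $j\ge 0$, and set
\[
\pi=\bigoplus_{j=0}^\infty\pi_{t_j},\qquad\Phi(x)=\left(t_j^{(1-\alpha)/2}\,\Phi_{t_j}(x)\right)_{j=0}^\infty.
\]
By Theorem~\ref{thm:Main}\ref{M:bound} with $M=1$, $\abs{\pi}\lesssim 1$ and $\Phi$ is well defined. It is clearly equivariant. Splitting the sum according to whether $t_j\ge\abs{s}$ or not, we get
\[
\sum_{j=0}^\infty t_j^{1-\alpha}\frac{t_j}{t_j^2+s^2}\approx_\alpha\abs{s}^{-\alpha},\quad 0<\abs{s}\le\frac12.
\]
By Theorem~\ref{thm:Main}\ref{M:trig}, $(\Phi(x_n))_{n=0}^\infty$ is equivalent to $(\tau_n)_{n=0}^\infty$ in $\HH_{-\alpha}$, uniformly over all geodesic rays.

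Multiplication by $\tau_1$ is an isometry of $\HH_{-\alpha}$. So, by Theorem~\ref{thm:Ans}, $(\tau_n)_{n=0}^\infty$ is a basic sequence with the same Besselian and Hilbertian exponents as the whole trigonometric system. If $A$ has at most $m$ elements and $q=2/(1+\alpha)$, then, as in \cite[Lemma 2.4]{Ansorena},
\[
\Big\lVert\sum_{n\in A}c_n\Phi(x_n)\Big\rVert\lesssim_\alpha\norm{(c_n)_{n\in A}}_q\le m^{\alpha/2}\norm{(c_n)}_2\lesssim_\alpha m^{\alpha/2}\Big\lVert\sum_nc_n\Phi(x_n)\Big\rVert.
\]
Thus $\unc_m\lesssim_\alpha m^{\alpha/2}$. Conversely, by the parallelogram law there are signs $(\epsilon_n)$ with $\norm{\sum_{n=0}^{2m}\epsilon_n\Phi(x_n)}\lesssim_\alpha m^{1/2}$, whereas $\norm{\sum_{n=0}^{2m}\Phi(x_n)}\approx_\alpha m^{(1+\alpha)/2}$. The second vector is the difference of two coordinate projections of the first. Hence $\unc_{2m+1}\gtrsim_\alpha m^{\alpha/2}$, and the result follows because $(\unc_m)_{m=1}^\infty$ is non-decreasing.
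\end{proof}

\begin{thebibliography}{99}

\bibitem{Ansorena}
J.~L. Ansorena, \emph{Fourier coefficients of functions in power-weighted $L_2$-spaces and conditionality constants of bases in Banach spaces}, arXiv preprint, September 2021.

\bibitem{Babenko}
K.~I. Babenko, \emph{On conjugate functions}, Doklady Akad. Nauk SSSR (N.S.) \textbf{62} (1948), 157--160.

\bibitem{BS}
K. Boucher and J. \v{S}pakula, \emph{Sobolev spaces and uniform boundary representations}, arXiv:2306.09999.

\bibitem{Cannon}
J.~W. Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata \textbf{16} (1984), 123--148.

\bibitem{DKK}
S.~J. Dilworth, N.~J. Kalton, and D. Kutzarova, \emph{On the existence of almost greedy bases in Banach spaces}, Studia Math. \textbf{159} (2003), 67--101.

\bibitem{Dooley}
A.~H. Dooley, \emph{Heisenberg-type groups and intertwining operators}, J. Funct. Anal. \textbf{212} (2004), 261--286.

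\bibitem{GW}
G. Garrig\'os and P. Wojtaszczyk, \emph{Conditional quasi-greedy bases in Hilbert and Banach spaces}, Indiana Univ. Math. J. \textbf{63} (2014), 1017--1036.

\bibitem{GH}
E. Guentner and N. Higson, \emph{Weak amenability of CAT(0)-cubical groups}, Geom. Dedicata \textbf{148} (2010), 137--156.

\bibitem{Lafforgue}
V. Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. \textbf{6} (2012), 1--197.

\bibitem{Mineyev}
I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. \textbf{11} (2001), 807--839.

\bibitem{MY}
I. Mineyev and G. Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. \textbf{149} (2002), 97--122.

\bibitem{Ozawa}
N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. \textbf{2} (2008), 271--280; arXiv:0704.1635.

\bibitem{Pisier}
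G. Pisier, \emph{Are unitarizable groups amenable?}, Infinite groups: geometric, combinatorial and dynamical aspects, Progr. Math., vol. 248, Birkh\"auser, Basel, 2005, pp. 323--362.

\bibitem{PS}
T. Pytlik and R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. \textbf{157} (1986), 287--309.

\bibitem{Ruelle}
D. Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. \textbf{34} (1976), 231--242.

\bibitem{Valette}
A. Valette, \emph{Weak amenability of right-angled Coxeter groups}, Proc. Amer. Math. Soc. \textbf{119} (1993), 1331--1334.

\bibitem{V1}
I. Vergara, \emph{The $M_d$-approximation property and unitarisability}, arXiv:2202.12198.

\bibitem{V2}
I. Vergara, \emph{Some remarks on $M_d$-multipliers and approximation properties}, arXiv:2509.07861.

\end{thebibliography}

\end{document}
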